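\documentclass[11pt,openany]{report}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem*{theono}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{Step #1:}}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Cx}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\teich}{\mathrm{Teich}}
\newcommand{\mcg}{\mathrm{Mod}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\core}{\operatorname{core}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cc}{\mathbf C}
\newcommand{\sla}{\mathfrak{sl}_2}

\title{Hyperbolic volumes of mapping tori\\ in polynomial time}
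\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the hyperbolic volume of a closed pseudo-Anosov mapping torus can be computed, to any accuracy, in deterministic polynomial time. The monodromy is given as a product of powers of Dehn twists, with exponents written in binary. The running time is bounded by one polynomial in the genus, the size of this product and the number of digits requested.

The problem was approached by De Capua, who estimated the volume from a train track splitting sequence up to multiplicative and additive constants depending on the surface. Our algorithm instead follows a path of quasi-Fuchsian groups and integrates the variation of their renormalised volume. It rests on geometric estimates whose constants are polynomial in the genus. Along the way we obtain a polynomial-time version of Bers' simultaneous uniformisation.
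\end{abstract}

\chapter*{Preface}

Let $S$ be a closed oriented surface of genus $g\geq2$ and let $\psi\in\mcg(S)$ be pseudo-Anosov. Thurston \cite{thurston} proved that the mapping torus $M_\psi$ is hyperbolic. Its volume is therefore determined by $\psi$, but the proof, which extracts a limit of quasi-Fuchsian groups by compactness, does not say how to find this number.

Brock \cite{brock} showed that $\vol(M_\psi)$ is comparable to the translation distance of $\psi$ in the pants graph. De Capua \cite{decapua} expressed the latter, again up to constants, as the number of splits in a train track splitting sequence from which long runs of Dehn twists have been removed. His aim was an effective computation of the volume. The constants in both comparisons depend on $S$. Here we compute the volume itself.

In \S\ref{sec:base} we fix a family $\mathcal C$ of $O(g)$ curves on $S$. It contains the Lickorish curves and a separating curve of each topological type. Mapping classes are given by words
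$$w=T_{c_1}^{k_1}\cdots T_{c_m}^{k_m},\qquad c_i\in\mathcal C,\quad k_i\in\Z\setminus\{0\},$$
and the \emph{size} of such a word is $|w|=\sum_i\log_2(1+|k_i|)$. The main result of this work is Theorem \ref{thm:main}:

\begin{theono}
There is a deterministic algorithm which, given $g$, a word $w$ representing a pseudo-Anosov class $\psi$, and an integer $N$, returns $\vol(M_\psi)$ with error at most $2^{-N}$. The number of bit operations is bounded by a polynomial in $g$, $|w|$ and $N$.
\end{theono}

To our knowledge, no polynomial bound appears in the literature even for a fixed genus and exponents $\pm1$. Manning \cite{manning}, following Casson, gave an algorithm to find hyperbolic structures on closed 3-manifolds. Kuperberg \cite{kuperberg} and Scull \cite{scull} gave algorithms whose running times are bounded by towers of exponentials in the number of tetrahedra. Lackenby \cite{lackenby} asks how hard the problem really is, pointing to the success of numerical methods which come with no guarantee. Baroni \cite{baroni} studied certificates for the hyperbolicity of fibred manifolds, which is a decision problem. Note that our input can be exponentially shorter than any triangulation of $M_\psi$: in a fixed genus, the least number of tetrahedra is comparable to the translation length of $\psi$ in the ordinary word metric \cite{lp}.

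The proof has two halves. Let $X$ be a base point in Teichm\"uller space and let $V_R$ denote the renormalised volume of quasi-Fuchsian manifolds. Brock--Bromberg \cite{bb2} and Kojima--McShane \cite{km} showed that $V_R(\psi^nX,X)$ grows like $n\vol(M_\psi)$. Dividing by $n$ leaves an error of order $1/n$, which is too large for us. In the first half (Theorem \ref{thm:convergence}) we prove that
$$\big|V_R(\psi^{n+1}X,X)-V_R(\psi^nX,X)-\vol(M_\psi)\big|\leq2^{-N}
\qquad\text{for } n\geq Cg^C(|w|+N),$$
where $C$ is universal. The argument is the inflexibility method of McMullen \cite{mcm1} and Brock--Bromberg \cite{bb1}, with control on the genus. That control comes from counting curves in a sweepout, as in \cite{bb1,apt}.

In the second half (Theorem \ref{thm:bers}) we compute $V_R(wX,X)$, and the quasi-Fuchsian group itself, for any word $w$. The group is described by two projective structures with the same holonomy. We follow this solution from the Fuchsian locus, alternating Newton's method with analytic continuation. An exact computation cannot discard long runs of twists as \cite{decapua} does. We go round them through complex earthquakes \cite{mcm2}, so that $T_c^k$ costs about $\log|k|$ steps. The same logarithmic weighting appears in the work of Dynnikov and Wiest \cite{dw}.

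The main obstacle is that the equation between the two holonomies involves words of exponential length. Evaluated naively, they produce numbers with exponentially many digits. We rewrite them as geodesic words with the algorithm of Holt, Lohrey and Schleimer \cite{hls}, and prove that every subword then has polynomial length in the 3-manifold. The geometric statement behind this is Proposition \ref{prp:centres}, a quantitative relative of Mj's ladders \cite{mj}.

Holonomies of projective structures have been used to draw Bers slices \cite{kswy}. The preprint \cite{numerical} studies renormalised volume numerically on one-dimensional Teichm\"uller spaces, with pseudo-Anosov examples. We treat only closed fibres, and we make no attempt to optimise the degree of the polynomial.

Chapter 1 collects the results we quote and constructs the path along which the algorithm moves. Chapter 2 contains the geometric estimates. Chapter 3 describes the algorithm and proves the main statement.

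\chapter{Background}

\section{Essentials on quasi-Fuchsian manifolds}

The letter $C$ denotes a positive constant, independent of $g$ and of all other data, whose value may change from line to line. We write $\poly(a,b,\ldots)$ for a bound of the form $(2+a+b+\cdots)^C$. To compute a quantity \emph{to $N$ digits} is to do so with error at most $2^{-N}$.

Let $\pi=\pi_1(S)$. Commutation is transitive on $\pi\setminus\{1\}$, and maximal cyclic subgroups of $\pi$ are malnormal. We denote by $d_T$ the Teichm\"uller distance and by $d_\cc$ the distance in the curve graph.

For $Z,Y\in\teich(S)$, let $Q(Z,Y)=\Hy^3/\rho(\pi)$ be the quasi-Fuchsian manifold whose \emph{top} conformal boundary $\Omega_+/\pi$ is $Z$ and whose \emph{bottom} one $\Omega_-/\pi$ is the mirror image of $Y$. Let $H$ be the convex hull of the limit set and $\core(Q)=H/\pi$. The \emph{width} of $Q$ is the distance between the two components of $Q\setminus\core(Q)$.

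\begin{theo}\label{thm:quoted}
\begin{enumerate}
\item \textup{(\cite{emm})} The nearest point retractions from $\Omega_+$ and $\Omega_-$, with their Poincar\'e metrics, give equivariant $2$-Lipschitz maps $r_Z,r_Y:\Hy^2\to H$.
\item \textup{(\cite[Corollary 3]{tholozan})} Given $\rho$, the points of $\teich(S)$ for which there is an equivariant map $\Hy^2\to\Hy^3$ with Lipschitz constant less than $3$ form a set homeomorphic to $\teich(S)$.
\item \textup{(\cite{gt})} If $\psi$ is pseudo-Anosov, then $d_\cc(\alpha,\psi^n\alpha)\geq n/(Cg^2)$ for every curve $\alpha$ and every $n\geq0$.
\end{enumerate}
\end{theo}

The renormalised volume $V_R(Z,Y)$ of $Q(Z,Y)$ is a smooth function. It vanishes for $Z=Y$ and is invariant under the diagonal action of $\mcg(S)$. Beyond this we only need the following properties.

\begin{theo}\label{thm:vr}
\begin{enumerate}
\item \textup{(\cite{ks,schlenker,bbb})} If $Z$ varies in the direction of a Beltrami differential $\mu$, then $dV_R=\re\int_Z\varphi\mu\,dx\,dy$, where $\varphi$ is the Schwarzian derivative of the uniformising map $\Hy^2\to\Omega_+$.\footnote{Sign conventions vary in the literature. The sign is immaterial for the main theorem, since volumes are positive.}
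\item \textup{(\cite{schlenker,bridgeman})} The volumes of $\core(Q)$ and of its $1$-neighbourhood differ from $V_R$ by at most $Cg$.
\item \textup{(\cite[Theorem 1.1]{bb2}, \cite{km})} For $\psi$ pseudo-Anosov and $Z$ fixed, the quantity $\vol\core Q(\psi^nZ,\psi^{-n}Z)-2n\vol(M_\psi)$ is bounded in $n$.
\end{enumerate}
\end{theo}

By the Kraus--Nehari inequality, a conformal embedding of a Euclidean disc of radius $d$ has Schwarzian derivative at most $6/d^2$ at the centre. Hence Theorem \ref{thm:vr} gives
\begin{equation}\label{eqn:volume}
\vol\core Q(Z,Y)\leq Cg\,(1+d_T(Z,Y)).
\end{equation}
A $K$-quasiconformal conjugacy changes real translation lengths by a factor at most $K$. So, for $\gamma\neq1$,
\begin{equation}\label{eqn:length}
\text{the translation length of }\rho(\gamma)\text{ is at least }e^{-2d_T(Z,Y)}\operatorname{systole}(Y).
\end{equation}

\section{The base surface and its twists}\label{sec:base}

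Stand $2g-2$ regular right-angled hyperbolic pentagons side by side on a geodesic line. They form a right-angled polygon whose sides, in order, are the base and $\alpha_0,\beta_1,\alpha_1,\ldots,\beta_g,\alpha_g$. Double it along the $\alpha_i$ to get a planar surface with $g+1$ boundary components. Double again along the whole boundary. The result is a closed hyperbolic surface $X$ of genus $g$, which we identify with $S$. Let $\sigma$ be the reflection given by the second doubling.

Let $\mathcal C$ consist of the closed geodesics in the 1-skeleton of the tiling, except the one containing the base. These are:
\begin{itemize}
\item the chain of curves containing the sides $\alpha_i$ and $\beta_i$, which keep these names;
\item two further curves meeting $\beta_i$, for each $1<i<g$;
\item a separating curve meeting $\alpha_i$, for each $0<i<g$.
\end{itemize}
They include the Lickorish curves, so their twists generate $\mcg(S)$. Each of them is simple, $\sigma$-invariant and made of two or four edges.

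Fix $c\in\mathcal C$, of length $\ell$. Lift it to the imaginary axis in the upper half-plane, with coordinate $z$, and put $\zeta=\ell^{-1}\log(z/i)$. Thus $c=\mathbb R/\Z$. Fix a small universal dyadic number $\delta>0$, such that the collars $\{|\im\zeta|<2\delta\}$ are embedded, and disjoint for disjoint curves.

\begin{defin}
For $\im\tau>-\delta$, the surface $X_\tau$ is obtained from $X$ by replacing the collar $\{|\im\zeta|<\delta\}$ of $c$ with
$$A_\tau=\{-\delta<\im\zeta<\im\tau+\delta\}/\Z.$$
The gluing is $\zeta\mapsto\zeta$ along the lower boundary and $\zeta\mapsto\zeta+\tau$ along the upper one. The marking is given by the affine map of the collar onto $A_\tau$. The \emph{reference projective structure} on $X_\tau$ has the hyperbolic charts outside $A_\tau$ and the chart $e^{\ell\zeta}$ inside.
\end{defin}

We let $\mcg(S)$ act so that $u^{-1}X$ is the surface $X$ marked by $u$. We choose the handedness of twists so that $X_{\tau+k}=T_c^kX_\tau$.

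\begin{defin}
The \emph{path} of a word $w$ joins $X$ to $wX$ in $\teich(S)$. A letter $T_c^k$, preceded by the prefix $u$, contributes two straight \emph{legs}:
$$uX_\tau,\ \ \tau\text{ from }0\text{ to }\tfrac{k+i|k|}2;\qquad
uT_c^kX_\tau,\ \ \tau\text{ from }\tfrac{-k+i|k|}2\text{ to }0 .$$
On both legs $\tau$ lies in the sector $\Sigma=\{|\re\tau|\leq\im\tau\}$.
\end{defin}

\begin{lemma}\label{lem:path}
The path of $w$ has Teichm\"uller length at most $C|w|$. Each of its points has a simple closed geodesic $\alpha$ of length at most $C$ with $d_\cc(\alpha,\alpha_0)\leq C|w|$.
\end{lemma}
\begin{proof}
The affine maps between the annuli $A_\tau$ show that $\tau\mapsto X_\tau$ is Lipschitz for the hyperbolic metric of $\{\im\tau>-2\delta\}$. In that metric a leg has length at most $C\log(1+|k|)$.

Each $c\in\mathcal C$ is disjoint from some $\alpha_i$, and the $\alpha_i$ are pairwise disjoint. So $T_c^k$ moves $\alpha_0$ by at most $2$ in the curve graph. Moreover $\alpha_i$ keeps its collar in $X_\tau$, and thus has bounded length there.
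\end{proof}

\section{Compressed words}

Subdivide each pentagon into ten triangles, called \emph{chambers}, and let $G\subset X$ be the dual graph. It has $O(g)$ vertices. Its preimage in $\Hy^2$ is the Cayley graph of the reflection group $\Delta$ of the $(2,4,5)$ triangle. An edge path in $G$ is thus specified by its first chamber and a word in the three generators of $\Delta$. Note that $\Delta$ does not depend on $g$.

A \emph{straight-line program} is a list of words, each of which is a letter or the concatenation of two earlier entries. Its size is the length of the list, and its output is the last entry. Entries not used in forming the output are discarded. The length of the output, and a program for any specified subword, can be found in polynomial time.

\begin{theo}[\cite{hls}]\label{thm:hls}
Fix a hyperbolic group with a finite symmetric generating set. There is a polynomial-time algorithm which turns any straight-line program into one whose output is a geodesic word for the same element.
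\end{theo}

\chapter{Polynomial estimates for quasi-Fuchsian manifolds}

In this chapter $Q=Q(Z,Y)=\Hy^3/\rho(\pi)$.

\section{Sweepouts}

\begin{defin}
A \emph{Lipschitz surface} is a pair $(j,f)$, where $j$ is a Fuchsian representation of $\pi$ and $f:\Hy^2\to H$ is $4$-Lipschitz and $(j,\rho)$-equivariant.
\end{defin}

\begin{lemma}\label{lem:sweepout}
There is a continuous family $(j_s,f_s)_{s\in[0,1]}$ of Lipschitz surfaces with $f_0=r_Y$ and $f_1=r_Z$.
\end{lemma}
\begin{proof}
Join $Y$ to $Z$ by a path $j_s$ within the set of Theorem \ref{thm:quoted}(2). A map with Lipschitz constant less than $3$ at one parameter gives a continuous family of $4$-Lipschitz maps at nearby parameters, by precomposition with nearly isometric equivariant diffeomorphisms. Finitely many such families cover $[0,1]$, and we may start with $r_Y$ and end with $r_Z$. Pass from each family to the next by geodesic interpolation, and then project to $H$. Neither operation increases the Lipschitz constant.
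\end{proof}

\begin{lemma}\label{lem:margulis}
Suppose that two non-commuting elements of $\pi$ move $y\in\Hy^3$ by at most $D$. Then every nontrivial element moves $y$ by at least $e^{-D}/C$, and at most $Ce^{5D}$ elements move $y$ by at most $D$.
\end{lemma}
\begin{proof}
Let $h\neq1$ move $y$ by $\eta\leq1$. One of the two given elements, say $a$, does not commute with $h$. Then $aha^{-1}$ does not commute with $h$ either. Since $h$ moves $a^{-1}y$ by at most $Ce^D\eta$, both $h$ and $aha^{-1}$ move $y$ by at most this amount. The Margulis lemma gives the first claim. The second follows by comparing volumes of balls.
\end{proof}

By an area count, the shortest essential loop at any point of a closed hyperbolic surface of genus $g$ has length at most $D_g=C\log g$. This loop is simple. We take $D_g$ larger than the length bound in Lemma \ref{lem:path}.

\begin{lemma}[cf.\ \cite{bb1,apt}]\label{lem:width}
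Let $W$ be the width of $Q$. If the simple closed curves $\alpha$ and $\beta$ have length at most $D_g$ on $Y$ and on $Z$ respectively, then $d_\cc(\alpha,\beta)\leq\poly(g)(W+1)$.
\end{lemma}
\begin{proof}
Take an arc of length $W$ crossing the core. Let $\mathcal A$ be the set of simple closed curves on $S$ represented by a loop of length at most $4D_g$ based on this arc. At any point of $\Hy^3$, the primitive elements with displacement at most $4D_g+2$ either all commute, or number at most $\poly(g)$ by Lemma \ref{lem:margulis}. Therefore $\#\mathcal A\leq\poly(g)(W+1)$.

Each surface of Lemma \ref{lem:sweepout} lies in the core and separates the ends of $Q$ homologically, so it meets the arc. Hence some curve of $\mathcal A$ has $j_s$-length at most $D_g$. The open sets of parameters at which a given curve of $\mathcal A$ is shorter than $D_g+1$ therefore cover $[0,1]$. We obtain a chain from $\alpha$ to $\beta$ through distinct curves of $\mathcal A$, in which consecutive curves are shorter than $D_g+1$ on a common surface. By the collar lemma they intersect at most $\poly(g)$ times, so their distance in the curve graph is at most $\poly(g)$.
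\end{proof}

\section{Centres of ideal triangles}

A triple $\xi=(\xi_1,\xi_2,\xi_3)$ of distinct points of the Gromov boundary of $\pi$ spans an ideal triangle for each Fuchsian representation $j$. Denote its centre by $x_j(\xi)\in\Hy^2$. The aim of this section is the following statement.

\begin{prop}\label{prp:centres}
Let $V\geq g$. Suppose that $\vol\core(Q)\leq V$ and that all closed geodesics of $Q$ have length at least $e^{-V}$. Then, for every triple $\xi$,
$$d_{\Hy^3}\big(r_Y(x_Y(\xi)),\,r_Z(x_Z(\xi))\big)\leq\poly(V).$$
\end{prop}

We keep these hypotheses throughout the section. A point is \emph{$\varepsilon$-thick} if no nontrivial element moves it by less than $\varepsilon$.

\begin{lemma}\label{lem:thickcentres}
Fix a universal $\varepsilon>0$ and a triple $\xi$. Let $(j,f)$ range over the Lipschitz surfaces for which $x_j(\xi)$ is $\varepsilon$-thick. Then the points $f(x_j(\xi))$ lie in a union of $\poly(V)$ subsets of $\Hy^3$ of diameter at most $C$.
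\end{lemma}
\begin{proof}
Write $x=x_j(\xi)$.

\step{1} if $P$ is an open half-plane at distance at most $C$ from $x$, and $x\notin P$, then some element moving $x$ by at most $C\log g$ has a fixed point in the open arc at infinity of $P$.

Let $x'$ be the point of $\partial P$ nearest to $x$. Let $y\in P$ lie at distance $R$ from $x'$ on the perpendicular to $\partial P$, and choose $h\neq1$ moving $y$ by at most $D_g$. Suppose that the axis of $h$ misses $P$. Then the perpendicular from $y$ to the axis passes within distance $1$ of $x'$. At distance $t$ from the axis, the displacement $d$ of $h$ has $\sinh(d/2)$ proportional to $\cosh t$. So $h$ moves $x$ by at most $Ce^{D_g/2-R}$. For $R=D_g/2+C$, with $C$ large, this contradicts thickness. Hence the axis meets $P$, and $h$ is the required element.

\step{2} the surfaces fall into $\poly(V)$ types.

Let $P_1,P_2,P_3$ be the half-planes complementary to the triangle. Divide the arc at infinity of each $P_i$ into three parts of equal visual angle from $x$, and keep the outer two. Step 1 gives elements $h_1,\ldots,h_6$, moving $x$ by at most $C\log g$, whose attracting fixed points lie in these six arcs. The geodesic joining the two chosen points behind $P_i$ passes within distance $C$ of $x$.

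The $h_k$ do not all commute. So $f(x)$ is $\eta$-thick for some $\eta=1/\poly(g)$, by Lemma \ref{lem:margulis}. Fix a maximal $1$-separated subset of the $\eta$-thick part of $\core(Q)$. By Theorem \ref{thm:vr}(2) it has $\poly(V)$ points. Let $y$ be a lift of one of them within distance $1$ of $f(x)$.

The \emph{type} of $(j,f)$ is the orbit of $(y,h_1,\ldots,h_6)$ under $\pi$, which acts on the $h_k$ by conjugation. Each $h_k$ moves $y$ by at most $C\log g$. By Lemma \ref{lem:margulis} there are $\poly(V)$ types.

\step{3} surfaces of the same type give nearby points.

Suppose that a second surface $(j',f')$ has data $(\rho(\gamma)y,\gamma h_1\gamma^{-1},\ldots,\gamma h_6\gamma^{-1})$. The attracting fixed points of the $\gamma h_k\gamma^{-1}$ then lie in pairs in the three arcs cut out by $\xi$. This is a statement about the boundary of $\pi$, so we may read it using $j$. It says that $j(\gamma)$ carries the three geodesics of Step 2 into $P_1,P_2,P_3$ respectively. Thus $j(\gamma)x$ is within distance $C$ of all three half-planes, and so $d(x,j(\gamma)x)\leq C$. Therefore $\rho(\gamma)$ moves $f(x)$ by at most $C$. Finally, $f'(x_{j'}(\xi))$ is within distance $2$ of $\rho(\gamma)f(x)$.
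\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:centres}]
Take the family of Lemma \ref{lem:sweepout}, and put $x_s=x_{j_s}(\xi)$ and $o(s)=f_s(x_s)$. We bound the diameter of the path $o$. We repeatedly use that a connected set covered by $n$ sets of diameter at most $D$ has diameter at most $nD$.

Let $\varepsilon_0$ be a small Margulis constant. Let $I$ be a component of the set of parameters at which $x_s$ is not $\varepsilon_0$-thick. There is one primitive element $h$ which moves $x_s$ by at most $\varepsilon_0$ for all $s\in\bar I$. Its $j_s$-length $l$ lies between $e^{-V}/4$ and $\varepsilon_0$. Hence $x_s$ is within distance $V+C$ of its axis.

For each $\xi_i$ not fixed by $h$, let $x_s^i$ be the centre of the triple $(h^{-1}\xi_i,\xi_i,h\xi_i)$. Normalise so that $h$ is $z\mapsto e^lz$ and $\xi_i=\pm1$. Then $x^i_s$ lies on the unit circle at height comparable to $l$. So it has the same projection to the axis as $\xi_i$, it is within distance $V+C$ of the axis, and $h$ moves it by an amount between $1/C$ and $C$. The last fact and Lemma \ref{lem:margulis}, applied to $j_s$, show that $x_s^i$ is $\varepsilon$-thick for a universal $\varepsilon$. By Lemma \ref{lem:thickcentres}, each path $s\mapsto f_s(x_s^i)$, $s\in\bar I$, has diameter $\poly(V)$.

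The projection of $x_s$ to the axis is within distance $C$ of the median of the projections of $\xi_1,\xi_2,\xi_3$. Here the fixed points of $h$ project to $\pm\infty$, so they are never the median. Thus, for each $s\in\bar I$, we have $d(x_s,x_s^i)\leq2V+C$ for some $i$. It follows that $o(\bar I)$ is covered by three sets of diameter $\poly(V)$, and so has diameter at most some $J=\poly(V)$.

If $I=[0,1]$ we are done. Otherwise every $o(s)$ is within distance $J$ of a point $o(s')$ with $x_{s'}$ $\varepsilon_0$-thick. By Lemma \ref{lem:thickcentres} the whole path is covered by $\poly(V)$ sets of diameter $2J+C$.
\end{proof}

\section{Infinitesimal deformations}

View $\sla=\sla(\Cx)$ as the space of holomorphic vector fields on the sphere, with Killing form $B$. The cup product and $B$ define a pairing $\langle\cdot,\cdot\rangle$ on $H^1(\pi,\sla)$, where $\pi$ acts through $\rho$. We use two kinds of classes.

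A holomorphic quadratic differential $\phi$ on $\Omega_\pm/\pi$ is an infinitesimal change of the projective structure. The resulting change of holonomy is a class $e_\pm(\phi)$. Up to a universal factor, it is represented by the equivariant closed form $\phi(z)\,(v-z)^2\partial_v\,dz$ on $\Omega_\pm$, where $v$ is the coordinate on the sphere \cite{hubbard}.

Let $\mu$ be an invariant Beltrami differential which is smooth on $\Omega_+\cup\Omega_-$ and zero on the limit set. There is a continuous vector field $U$ on the sphere with $\bar\partial U=\mu$ and with spherical norm at most $C\|\mu\|_\infty$. The quasiconformal deformation defined by $\mu$ is the class $q(\mu)$ of the cocycle $\gamma\mapsto U-\rho(\gamma)_*U$. Note that
\begin{equation}\label{eqn:cocycle}
|U-\rho(\gamma)_*U|\leq C\|\rho(\gamma)\|^2\|\mu\|_\infty .
\end{equation}

The next identity is classical, and underlies quasi-Fuchsian reciprocity \cite{mcm3}.

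\begin{lemma}\label{lem:pairing}
There are universal constants $\kappa_\pm\neq0$ such that $\langle e_\pm(\phi),q(\mu)\rangle=\kappa_\pm\int_{\Omega_\pm/\pi}\phi\mu$.
\end{lemma}
\begin{proof}
For $z\in\Omega_\pm$, let $P_z\in\sla$ have the same value and the same first two $\partial$-derivatives at $z$ as $U$. This construction is natural under M\"obius maps and returns $U$ when $U\in\sla$. So $dP$ is an equivariant closed form representing $q(\mu)$, up to sign. Differentiating $P_z(z)=U(z)$ gives $(\partial_{\bar z}P_z)(z)=\mu(z)$. For $P\in\sla$, the number $B((v-z)^2\partial_v,P)$ is a fixed nonzero multiple of $P(z)$. Hence the wedge product of the two forms is a fixed multiple of $\phi\mu\,dz\wedge d\bar z$.
\end{proof}

The following estimate is a form of the inflexibility theorem of \cite{bb1}. We prove it in order to see that the constants are universal.

\begin{lemma}\label{lem:inflexible}
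Suppose that $Q$ has width $W\geq C$. The mixed second derivative of $V_R$, with respect to $Z$ and $Y$ in directions of unit Teichm\"uller norm, has absolute value at most $Ce^{-W/C}\vol\core(Q)$.
\end{lemma}
\begin{proof}
Represent the two directions by smooth Beltrami differentials $\mu_\pm$ on $\Omega_\pm$, of norm at most $2$. Varying $Y$ changes the top Schwarzian by some $\phi$ with $e_+(\phi)=q(\mu_-)$. By Theorem \ref{thm:vr}(1) the mixed derivative is $\re\int_Z\phi\mu_+$. By Lemma \ref{lem:pairing} it suffices to bound $\langle q(\mu_-),q(\mu_+)\rangle$.

\step{1} harmonic representatives.

Let $E\to Q$ be the flat bundle with fibre $\sla$, with its standard Hermitian metric. Let $\mu=\mu_\pm$ and let $U$ be as above. For $y\in\Hy^3$, let $s(y)$ be the $L^2$-orthogonal projection of $U$ to $\sla$, for the visual metric at $y$. This construction is also natural, and it is constant in $y$ when $U\in\sla$. So $\omega=ds$ is a closed $E$-valued form representing $q(\mu)$, up to sign. It depends only on $\mu$. It is given by integrating $U$ against a smooth kernel, so homogeneity gives $|\omega|\leq C$ everywhere.

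The map $U\mapsto d^*\omega(y)\in\sla$ is continuous, linear and equivariant under the stabiliser $\mathrm{SO}(3)$ of $y$. It vanishes on $\sla$. The adjoint representation occurs exactly once among the sections of the holomorphic tangent bundle of the sphere, namely as $\sla$ itself. Therefore $d^*\omega=0$.

\step{2} decay inside the core.

The Weitzenb\"ock formula for $E$ gives a universal $\kappa>0$ such that
$$\|d\theta\|^2+\|d^*\theta\|^2\geq4\kappa^2\|\theta\|^2$$
for all compactly supported $E$-valued 1-forms $\theta$ (\cite{mm}; see \cite{mp}). Let $t$ be the distance from $Q\setminus\core(Q)$ and let $\chi=e^{\kappa t}-1$. Taking $\theta=\chi\omega$,
$$4\kappa^2\int\chi^2|\omega|^2\leq\int|d\chi|^2|\omega|^2\leq2\kappa^2\int_{\core(Q)}(\chi^2+1)|\omega|^2 .$$
Hence $\int\chi^2|\omega|^2\leq C\vol\core(Q)$.

\step{3} conclusion.

Let $\lambda$ be the function of the distance from the bottom component of $Q\setminus\core(Q)$ which rises linearly from $0$ to $1$ on $[W/2-1,W/2]$ and is locally constant elsewhere. By Poincar\'e duality the pairing equals $\pm\int d\lambda\wedge B(\omega_-\wedge\omega_+)$. On the support of $d\lambda$ we have $t\geq W/2-1$. Step 2 and the Cauchy--Schwarz inequality give the claim.
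\end{proof}

\section{Convergence to the volume}

\begin{theo}\label{thm:convergence}
Let the word $w$ represent a pseudo-Anosov class $\psi$, and put $V_n=V_R(\psi^nX,X)$. If $n\geq Cg^C(|w|+N)$, then $|V_{n+1}-V_n-\vol(M_\psi)|\leq2^{-N}$.
\end{theo}
\begin{proof}
Let $Z$ run along the path of $w$, and let $Y$ run along its translate by $\psi^{-n-1}$. By invariance of $V_R$, the integral of the mixed derivative over this rectangle is $\pm(V_{n+2}-2V_{n+1}+V_n)$.

By Lemma \ref{lem:path} and \eqref{eqn:volume}, the cores of these manifolds have volume at most $Cg|w|(n+2)$. The same lemma gives curves of length at most $D_g$ on $Z$ and $Y$, within distance $C|w|$ of $\alpha_0$ and $\psi^{-n-1}\alpha_0$ respectively. By Theorem \ref{thm:quoted}(3) and Lemma \ref{lem:width}, the width is at least $n/\poly(g)-C|w|$. For $n$ in the stated range, Lemma \ref{lem:inflexible} then gives
$$|V_{n+2}-2V_{n+1}+V_n|\leq Cg|w|^3n\,\exp\big(C|w|-n/\poly(g)\big).$$
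Summing, we see that $V_{n+1}-V_n$ converges, and is within $2^{-N}$ of its limit for $n$ as stated. The limit is also the limit of $V_{2n}/2n$, which is $\vol(M_\psi)$ by Theorem \ref{thm:vr}(2) and (3).
\end{proof}

\chapter{Computing the hyperbolic volume}

Along each leg of the path of a word, the manifolds to be considered have the form $Q(uX_\tau,X)\cong Q(X_\tau,u^{-1}X)$. In the first two sections of this chapter we fix $c$ and $u$ and put $Y=u^{-1}X$. The bottom boundary is always the mirror image $\bar X$ of $X$, and a loop $x$ on the top is homotopic to the loop $u(x)$ on the bottom.

\section{Quadratic differentials and holonomy}

Fix a universal $r>0$ much smaller than $\delta$. Choose a finite $r$-dense set of computable points in the interior of a chamber, and copy it to all chambers. This gives points $p_1,\ldots,p_\nu\in X$ with $\nu=O(g)$. We take the vertices of $G$ among them. Let $z_i$ be a computable M\"obius coordinate identifying the disc of radius $100r$ about $p_i$ with the unit disc, with $z_i(p_i)=0$. We require the discs meeting the collar of $c$ to have diameter less than $\delta/10$ in the coordinate $\zeta$.

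For $\im\tau>-\delta/2$ these discs embed projectively in $X_\tau$. Near $c$ we use the gluing $\zeta\mapsto\zeta$ or $\zeta\mapsto\zeta+\tau$, according to the side on which $p_i$ lies. For a holomorphic quadratic differential $\varphi$ on $X_\tau$, let $J\varphi\in\Cx^\nu$ list its values at the $p_i$ in these charts. Let $a(\varphi)=\int_0^1\varphi(\zeta)\,d\zeta$ be its constant Fourier coefficient on $A_\tau$. Everything said for $\tau=0$ applies also to $\bar X$, with the conjugate charts.

Let $\varphi_\tau^+$ and $\varphi_\tau^-$ be the Schwarzian derivatives of the top and bottom projective structures of $Q(X_\tau,Y)$, relative to the reference structures. The vector to be computed is
$$\mathbf z(\tau)=(J\varphi^+_\tau,J\varphi^-_\tau)\in\Cx^{2\nu}.$$
It does not change when we pass from one leg to the next, since the surfaces and their charts agree there.

\begin{lemma}\label{lem:holomorphic}
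The coordinates of $\mathbf z(\tau)$, and $a(\varphi^+_\tau)$, are holomorphic and bounded by $C$ on $\{\im\tau>-\delta/2\}$. The change of $V_R$ along the two legs of a letter is
$$-\frac12\im\int a(\varphi_\tau^+)\,d\tau,$$
the integral being taken over both legs.
\end{lemma}
\begin{proof}
The developing maps are injective, so the bounds follow from the Kraus--Nehari inequality.

For $\tau$ near $\tau_0$, the surface $X_\tau$ is obtained from $X_{\tau_0}$ by the map $\zeta\mapsto\zeta+(\tau-\tau_0)h(\im\zeta)$, where $h$ rises from $0$ to $1$ across a thin band in $A_{\tau_0}$. Its Beltrami coefficient is holomorphic in $\tau$. We may place the band above $\{\im\zeta=0\}$, or below $\{\im\zeta=\im\tau_0\}$. With one of these choices, the map is the identity in our charts near a given $p_i$, or near the circle $\{\im\zeta=0\}$. Holomorphy then follows from the Ahlfors--Bers theorem \cite{ab}, which applies on the bottom too.

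The derivative of this Beltrami coefficient is $\frac i2h'\,d\tau$. Its pairing with a differential $\varphi$ is $\frac i2a(\varphi)\,d\tau$. Let $a_F(\tau)$ be the value of $a$ on the Schwarzian of the Fuchsian structure of $X_\tau$, relative to the reference one. Theorem \ref{thm:vr}(1) gives
$$dV_R=-\tfrac12\im\big((a(\varphi_\tau^+)-a_F(\tau))\,d\tau\big).$$
The reflection $\sigma$ induces an anticonformal map $X_\tau\to X_{-\bar\tau}$ which respects the reference structures. On the annulus it has the form $\zeta\mapsto\pm\bar\zeta+\mathrm{const}$. So $a_F(-\bar\tau)=\overline{a_F(\tau)}$. The map $\tau\mapsto-\bar\tau$ exchanges the two legs and reverses their directions. Hence the integrals of $a_F\,d\tau$ over the two legs are complex conjugate, and their sum is real.
\end{proof}

From now on $\tau\in\Sigma$. We give $X_\tau$ the metric which is $\ell|d\zeta|$ on the cylinder $\{0\leq\im\zeta\leq\im\tau\}$ and the metric of $X\setminus c$ elsewhere. It is of class $C^{1,1}$. On each disc it is a constant multiple of $|dz_i|$ to within one per cent, as $\delta$ and $r$ are small. Let $\|\varphi\|$ be the supremum norm in this metric. Then
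\begin{equation}\label{eqn:values}
\|\varphi\|\leq C|J\varphi| .
\end{equation}
Indeed, by the maximum principle on the flat cylinder, the supremum is attained at a point with $|z_i|\leq1/50$ for some $i$. The Schwarz lemma shows that the norm of $\varphi$ at $p_i$ is at least half as large.

For $\mathbf v\in\Cx^\nu$, let $\Pi\mathbf v$ be the holomorphic quadratic differential $\varphi$ minimising $|J\varphi-\mathbf v|$. The map $\Pi$ is complex linear. Let
$$U_i=\{|z_i|<1/10\}\quad(1\leq i\leq\nu),\qquad U_0=\{-\delta/2<\im\zeta<\im\tau+\delta/2\}.$$
Define $U_i'$ in the same way, with $1/20$ and $\delta/4$ in place of $1/10$ and $\delta/2$. The $U_i'$ still cover $X_\tau$.

\begin{lemma}\label{lem:differentials}
Let $\tau\in\Sigma$ and $\mathbf v$ be dyadic, with $|\mathbf v|\leq Cg$. One can compute $\Pi\mathbf v$ to $N$ digits on all the $U'_i$, as a polynomial or a trigonometric polynomial, in time polynomial in $g$, $N$ and the bit size of $\tau$ and $\mathbf v$.
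\end{lemma}
\begin{proof}
Let $\epsilon=2^{-M}$, with $M$ to be chosen. Let $\Lambda$ denote any bound of the form $\poly(g,|\tau|,M)$.

\step{1} the operator $\bar\partial$ on quadratic differentials has a right inverse of $L^2$-norm at most $\Lambda$.

By duality it suffices to prove $\|s\|_2\leq\Lambda\|\bar\partial s\|_2$ for vector fields $s$. The curvature is $-1$ on $X\setminus c$ and $0$ on the cylinder. So the Bochner formula gives
$$\|\nabla s\|_2^2+\int_{X\setminus c}|s|^2\leq C\|\bar\partial s\|_2^2 .$$
Integrating along the vertical segments of $A_\tau$, we bound the $L^2$-norm on the cylinder too, at the cost of a factor $C(1+|\tau|)$.

\step{2} a least squares problem.

Consider tuples $f=(f_0,\ldots,f_\nu)$ of local quadratic differentials. For $i\geq1$, the coefficient of $f_i$ is a polynomial in $z_i$ of degree less than $M'$. The coefficient of $f_0$ is a combination of the functions
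$$1,\qquad e^{2\pi in(\zeta+i\delta)},\qquad e^{-2\pi in(\zeta-\tau-i\delta)}\qquad(0<n<M'),$$
which are bounded by $1$ on $A_\tau$. Let $|f|$ be the Euclidean norm of the list of all coefficients.

If $i\geq1$ and $U_i$ meets $U_k$, or very nearly does, then $\{|z_i|\leq1/2\}$ lies well inside the $k$-th chart. Let $Df$ list, for these pairs, the first $M$ Taylor coefficients of $f_i-f_k$ in the coordinate $z_i$. We minimise
$$\mathcal E(f)=|Jf-\mathbf v|^2+\epsilon|f|^2+\epsilon^{-1}|Df|^2 ,$$
with $M'=CM$ for a large $C$. This amounts to a linear system of polynomial size, with explicit entries and condition number at most $(\Lambda/\epsilon)^C$. It can be solved to any number of digits in polynomial time.

\step{3} the minimiser $f$ approximates $\varphi_*=\Pi\mathbf v$.

By \eqref{eqn:values}, the truncated expansions of $\varphi_*$ form a tuple $f_*$ with $|f_*|\leq\Lambda$ and $|Df_*|\leq\Lambda\epsilon$. So
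$$\mathcal E(f)\leq|J\varphi_*-\mathbf v|^2+\Lambda\epsilon .$$
In particular $|f|\leq\Lambda\epsilon^{-1/2}$ and $|Df|\leq\Lambda\epsilon^{1/2}$. On $U_i\cap U_k$ we get
$$|f_i-f_k|\leq\Lambda\epsilon^{1/2}+\Lambda\epsilon^{-1/2}5^{-M}\leq\Lambda\epsilon^{1/2}.$$

Patch the $f_i$ together with a partition of unity subordinate to the $U_i$, with bounded derivatives. The result has $\bar\partial$-derivative at most $\Lambda\epsilon^{1/2}$. Step 1 corrects it to a holomorphic differential $\varphi$, and the mean value inequality gives $|\varphi-f_i|\leq\Lambda\epsilon^{1/2}$ on $U'_i$. Thus $|J\varphi-\mathbf v|^2\leq|J\varphi_*-\mathbf v|^2+\Lambda\epsilon^{1/2}$. By Pythagoras' theorem and \eqref{eqn:values}, $\|\varphi-\varphi_*\|\leq\Lambda\epsilon^{1/4}$. It remains to take $M=C(N+\log g+\log(2+|\tau|))$.
\end{proof}

A differential $\varphi$, added to the reference structure, defines a projective structure on $X_\tau$. At each vertex $p_i$ of $G$, normalise its developing map to be $z_i+O(z_i^3)$. An edge path $e$ in $G$ then has a transition matrix $\hol_\varphi(e)\in\mathrm{PSL}_2(\Cx)$, which is holomorphic in $\varphi$ and multiplicative in $e$. An edge which crosses $c$ at the point $\zeta$ is continued across the cylinder by the segment from $\zeta$ to $\zeta+\tau$.

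\begin{lemma}\label{lem:holonomy}
Let $e$ be an edge of $G$.
\begin{enumerate}
\item Its length in the Poincar\'e metric of $X_\tau$ is at most $C\log(2+|\tau|)$.
\item If $\|\varphi-\varphi_\tau^+\|\leq(1+|\tau|)^{-2}$, then $\|\hol_\varphi(e)\|\leq(2+|\tau|)^C$.
\item If moreover $\varphi=\Pi\mathbf v$, then $\hol_\varphi(e)$ can be computed to $N$ digits in polynomial time.
\end{enumerate}
The same holds on $\bar X$, with $\varphi^-_\tau$ in place of $\varphi_\tau^+$ and $0$ in place of $|\tau|$.
\end{lemma}
\begin{proof}
Outside the cylinder, $e$ is covered by boundedly many discs $U'_i$, on which $\varphi$ is bounded. Lift the rest of $e$ to the strip covering $A_\tau$, and let $d$ be the distance to the boundary of the strip. The quasi-Fuchsian developing map is injective on the strip, so its Schwarzian in the coordinate $\zeta$ is at most $6/d^2$. For the structure defined by $\varphi$ it is at most $C/d^2$.

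Since $\tau\in\Sigma$, we can cross the cylinder in $C\log(2+|\tau|)$ steps of length at most $d/20$, each starting from the centre of a disc of radius $d/10$. These discs project into $U_0'$. The Schwarz lemma gives (1).

Rescale each disc to unit size. The developing map is a ratio of solutions of $y''+\frac12\Phi y=0$, with $\Phi$ bounded. So each step contributes a bounded matrix, which proves (2). The power series of the solutions converge geometrically, which together with Lemma \ref{lem:differentials} proves (3).
\end{proof}

\section{A well-conditioned equation}

In this section $L\geq1$ is such that $u$ is given by a word of size at most $L$ and $|\tau|\leq2^L$. By Lemma \ref{lem:path} and its proof, $d_T(X_\tau,Y)\leq CL$. By \eqref{eqn:volume} and \eqref{eqn:length}, Proposition \ref{prp:centres} applies to $Q(X_\tau,Y)$ with $V=CgL$.

Using a spanning tree of $G$, fix generators $x_k$ of $\pi$ given by based loops with $O(g)$ edges. Fix also two such loops $x_A$ and $x_B$, freely homotopic to $\alpha_0$ and $\beta_1$. They do not commute. The \emph{test loops} are
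$$x_A,\quad x_B,\quad x_Ax_B,\quad x_k,\quad x_Ax_k,\quad x_Bx_k,\quad x_Ax_Bx_k .$$

\begin{lemma}\label{lem:subwords}
For each test loop $x$ one can compute, in time $\poly(g,L)$, a straight-line program for a closed path $\hat x$ in $G$ which is freely homotopic to $u(x)$. Every subpath $e$ of $\hat x$ satisfies $\|\hol_{\varphi_\tau^-}(e)\|\leq2^{\poly(g,L)}$.
\end{lemma}
\begin{proof}
\step{1} construction of $\hat x$.

The class $T_c^k$ acts on edge paths by a substitution. To each edge crossing $c$ it appends the $k$-th power of a suitably oriented closed path parallel to $c$. By repeated squaring and composition we get a program of size $\poly(g,L)$ for $u(x)$. Read it as a program for an element $\gamma\in\Delta$, and apply Theorem \ref{thm:hls}. If $\gamma=1$ we take $\hat x$ empty. Otherwise cut the geodesic word at its midpoint, as $vv'$. Apply Theorem \ref{thm:hls} again to $v'v$. Let $\hat x$ be the resulting path, starting at the chamber reached by $v$.

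Geodesic words are uniform quasi-geodesics in $\Hy^2$, and $\gamma$ has translation length at least $1/C$. So, up to bounded errors, the path $vv'$ descends along a perpendicular to the axis of $\gamma$, follows the axis, and climbs the $\gamma$-translate of the same perpendicular. Its first and last portions have the same word length, up to a bounded error. Hence its midpoint is within distance $C$ of the axis. Therefore a lift of $\hat x$ stays within distance $C$ of a fundamental segment $[y_0,\gamma y_0]$ of the axis.

\step{2} the points of this segment have nearby images under $r_Y$.

Each $y\in[y_0,\gamma y_0]$ is the projection of a point $\xi_y$ at infinity, to the left of the axis. It is within distance $1$ of the centre of the triple $(\gamma^-,\gamma^+,\xi_y)$, where $\gamma^\pm$ are the endpoints of the axis. All the $\xi_y$ lie between $\xi_{y_0}$ and $\gamma\xi_{y_0}$, and this remains true on the top surface. So the centres of these triples, taken for $X_\tau$, are within distance $1$ of a fundamental segment of the corresponding axis. By Lemma \ref{lem:holonomy}(1) that segment has length at most $CgL$. Proposition \ref{prp:centres} now shows that $r_Y([y_0,\gamma y_0])$ has diameter $\poly(g,L)$.

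\step{3} from distances to matrices.

Let $f$ be the bottom developing map, normalised at a vertex $p$. After rescaling source and target by a universal factor, $f$ is injective on the unit disc, which represents all of $\Hy^2$, and $f(z)=z+O(z^3)$. By the classical distortion theorems, the set omitted by $1/f$ lies in the disc of radius $2$ about $0$ and has diameter at least $2$. The highest point of the convex hull of its boundary therefore lies in a fixed compact subset of the upper half-space.

In other words, in the normalisation at $p$, the point $r_Y(p)$ is within distance $C$ of the standard base point of $\Hy^3$. So a path whose lift joins $p$ to $p'$ has a matrix of norm at most $C\exp d(r_Y(p),r_Y(p'))$. Steps 1 and 2 conclude.
\end{proof}

\begin{lemma}\label{lem:traces}
Lift the matrices $A=\rho(x_A)$, $B=\rho(x_B)$ and $\rho(x_k)$ to $\mathrm{SL}_2(\Cx)$. Suppose that they have norm at most $\Theta\geq2$ and that $|\tr[A,B]-2|\geq1/\Theta$. If an infinitesimal deformation of $\rho$ changes the trace of each test loop by at most $\eta$, then its class has a cocycle of norm at most $\Theta^C\eta$ on every $x_k$.
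\end{lemma}
\begin{proof}
The Gram determinant of $I,A,B,AB$ for the trace form is $\pm(\tr[A,B]-2)^2$. So these matrices are a basis of $M_2(\Cx)$, whose dual basis has norm at most $\Theta^C$. The structure constants of the algebra in this basis are fixed polynomials in $\tr A$, $\tr B$ and $\tr AB$.

Let $\partial$ be the linear map sending each basis element to its derivative. It follows that the bilinear map
$$(P,P')\mapsto\partial(PP')-\partial(P)P'-P\partial(P')$$
has norm at most $\Theta^C\eta$. This bilinear map is a fixed linear function of $\partial$, which vanishes exactly on derivations. All derivations of $M_2(\Cx)$ are inner. So, after an infinitesimal conjugation, $\|\partial\|\leq\Theta^C\eta$. The derivative of $\rho(x_k)$ then has pairing at most $\Theta^C\eta$ with each basis element, and the claim follows.
\end{proof}

\begin{prop}\label{prp:refine}
There is a bound $b=\poly(g,L)$ with the following property. Given a dyadic $\tau\in\Sigma$ with $|\tau|\leq2^L$, and given $\mathbf z(\tau)$ to $10b$ digits, one can compute $\mathbf z(\tau)$ and $a(\varphi_\tau^+)$ to $N$ digits in time polynomial in $g$, $L$, $N$ and the bit size of $\tau$.
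\end{prop}
\begin{proof}
For $\mathbf v=(\mathbf v_+,\mathbf v_-)\in\Cx^{2\nu}$ define
$$F(\mathbf v)=\Big(\mathbf v_+-J\Pi\mathbf v_+,\ \ \mathbf v_--J\Pi\mathbf v_-,\ \
\big(\tr^2\hol_{\Pi\mathbf v_+}(x)-\tr^2\hol_{\Pi\mathbf v_-}(\hat x)\big)_x\Big),$$
where $x$ runs over the test loops. The map $F$ is holomorphic and vanishes at $\mathbf z=\mathbf z(\tau)$. Let $\Theta$ denote any bound of the form $2^{\poly(g,L)}$.

\step{1} on a ball of radius $1/\Theta$ about $\mathbf z$, the map $F$ is bounded by $\Theta$ and can be evaluated to $N$ digits in polynomial time.

By \eqref{eqn:values} and Lemmas \ref{lem:differentials} and \ref{lem:holonomy}, only the terms involving $\hat x$ need attention. Consider the pairs consisting of an entry of the program for $\hat x$ and a starting chamber. Compute the final chamber of each pair, working forwards through the program. Then find the pairs actually used in $\hat x$, working backwards. We multiply matrices only for these pairs.

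Each of them is a subpath of $\hat x$. So, at $\mathbf v=\mathbf z$, all the intermediate matrices have norm at most $\Theta$ by Lemma \ref{lem:subwords}. As long as errors remain below $1$, each multiplication amplifies them by a factor at most $3\Theta$. There are polynomially many multiplications, so the total amplification is again $2^{\poly(g,L)}$. This applies both to rounding errors and to the change in the edge matrices as $\mathbf v$ varies, the latter being bounded by Cauchy's estimate.

\step{2} $|DF(\mathbf z)\dot{\mathbf v}|\geq|\dot{\mathbf v}|/\Theta$ for all $\dot{\mathbf v}$.

Let $\eta=|DF(\mathbf z)\dot{\mathbf v}|$ and $\phi_\pm=\Pi\dot{\mathbf v}_\pm$. Normalise $\rho$ to be the top holonomy. By Lemma \ref{lem:holonomy}(2), the test loops have matrices of norm at most $\Theta$. An element of real translation length $l$ has $|\tr|\geq l$ and $|\tr^2-4|\geq l^2$. So \eqref{eqn:length} shows that the traces of all test loops, and $\tr[A,B]-2$, have modulus at least $1/\Theta$.

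The class $e=e_+(\phi_+)-e_-(\phi_-)$ changes the squared trace of each test loop by at most $\eta$. By Lemma \ref{lem:traces} it has a cocycle of norm at most $\Theta\eta$ on the generators. The cup product can be computed on a triangulation of $S$ with $\poly(g)$ simplices, whose edges correspond to words of length $\poly(g)$ in the generators. Together with \eqref{eqn:cocycle}, this gives
$$|\langle e,q(\mu)\rangle|\leq\Theta\eta\,\|\mu\|_\infty$$
for every smooth $\mu$. Taking $\mu$ supported on one of $\Omega_\pm$ at a time, Lemma \ref{lem:pairing} yields $\int|\phi_\pm|\leq\Theta\eta$. Hence $|J\phi_\pm|\leq\Theta\eta$ by the mean value inequality. Also $|\dot{\mathbf v}_\pm-J\phi_\pm|\leq\eta$, and the claim follows.

\step{3} Newton's method.

Choose $b\geq10$ such that $2^b$ exceeds the bounds of Steps 1 and 2. By Cauchy's estimate, $\|D^2F\|\leq2^{3b+4}$ on the ball of radius $2^{-b-1}$ about $\mathbf z$. Let $\mathbf v_0$ be the given approximation. Using finite differences, compute a matrix $P$ within $2^{-7b}$ of $DF(\mathbf v_0)$. Then $\|P-DF\|\leq2^{-6b}$ on the ball of radius $2^{-10b}$ about $\mathbf z$. By Step 2 the left inverse $P^+=(P^*P)^{-1}P^*$ has norm at most $2^{b+1}$.

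On that ball, the map $\mathbf v\mapsto\mathbf v-P^+F(\mathbf v)$ therefore divides the distance to $\mathbf z$ by at least $4$. Iterating it $N$ times, with $N+Cb$ working digits, gives $\mathbf z$ to $N$ digits. Finally, Lemma \ref{lem:differentials} and \eqref{eqn:values} give $a(\varphi_\tau^+)$.
\end{proof}

\section{Proof of the main statement}

Proposition \ref{prp:refine} needs an exponentially good first guess, so on its own it only allows exponentially short steps along the path. Holomorphic dependence on $\tau$ turns these into long steps.

\begin{theo}\label{thm:bers}
Given $g$, any word $w$, and $N$, one can compute the following to $N$ digits in time $\poly(g,|w|,N)$: the renormalised volume $V_R(wX,X)$, and matrices generating the quasi-Fuchsian group of $Q(wX,X)$.
\end{theo}
\begin{proof}
Let $L=\lceil|w|\rceil+1$. Take $b$ from Proposition \ref{prp:refine}, large enough that $b\geq C+g$, and put $K=20b+N+L$. We compute $\mathbf z$ along the path of $w$. At the starting point the group is Fuchsian, so $\mathbf z=0$.

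\step{1} one long step.

Suppose that we know $\mathbf z$ to $11b$ digits at a dyadic point $\tau_0$ of a leg. Put $R=\im\tau_0+\delta/2$. By Lemma \ref{lem:holomorphic}, the function $\mathbf f(\tau)=(\mathbf z(\tau),a(\varphi^+_\tau))$ is holomorphic and bounded by $Cg$ on the disc of radius $R$ about $\tau_0$.

Choose $K$ nodes $\tau_0+k\,2^{-2K}(\pm1+i)$, for $0\leq k<K$, on the ray containing the leg. By Cauchy's estimate, our approximation to $\mathbf z(\tau_0)$ gives $\mathbf z$ to $10b$ digits at every node. So Proposition \ref{prp:refine} computes $\mathbf f$ at the nodes to any polynomial number of digits.

Let $\mathbf p$ be the polynomial of degree less than $K$ which interpolates $\mathbf f$ at the nodes. They all lie within $R/10$ of $\tau_0$. Hermite's integral formula gives
$$|\mathbf f(\tau)-\mathbf p(\tau)|\leq Cg\,(2/9)^K\qquad\text{for }|\tau-\tau_0|\leq R/10 .$$
On this disc, Lagrange's formula amplifies errors in the data by at most $K(2^{2K}R)^K$, a number with polynomially many digits. So in polynomial time we obtain a polynomial approximating $\mathbf f$ to within $Cg\,4^{-K}$ on the whole disc. In particular we know $\mathbf z$ to $11b$ digits throughout it. Errors do not accumulate, since each step begins by refining the current value.

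\step{2} the whole path.

We advance along each leg in steps of length between $R/20$ and $R/10$, except possibly for the last step. We choose their endpoints to have a bounded number of binary digits after the point. A leg of the letter $T_c^k$ takes at most $C\log(1+|k|)$ steps, so there are at most $CL$ steps in all.

On each step we integrate the last coordinate of the approximating polynomial. By Lemma \ref{lem:holomorphic}, $-\frac12$ times the imaginary part of the sum is $V_R(wX,X)$, with error at most $CgL\,2^L4^{-K}\leq2^{-N}$. At the end of the path we refine $\mathbf z$ once more. The bottom holonomies of the loops $x_k$, computed by Lemma \ref{lem:holonomy}, generate the group.
\end{proof}

\begin{theo}\label{thm:main}
There is a deterministic algorithm which, given $g\geq2$, a word $w$ representing a pseudo-Anosov class $\psi\in\mcg(S)$, and $N$, computes $\vol(M_\psi)$ to $N$ digits in $\poly(g,|w|,N)$ bit operations.
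\end{theo}
\begin{proof}
Take $n=\lceil Cg^C(|w|+N+2)\rceil$, with $C$ as in Theorem \ref{thm:convergence}. The words $w^n$ and $w^{n+1}$ have size $\poly(g,|w|,N)$. Compute $V_R(w^nX,X)$ and $V_R(w^{n+1}X,X)$ to $N+2$ digits by Theorem \ref{thm:bers}, and subtract the first from the second. By Theorem \ref{thm:convergence}, the result differs from $\vol(M_\psi)$ by at most $3\cdot2^{-N-2}$.
\end{proof}

\end{document}
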